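# Mapping Tori and Symmetry-Enforced Gaplessness for Higher-Form Symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite-order anomalies in spacetime dimension $d\ge4$ are carried by a unitary topological field theory with a unique vacuum in which a prescribed set of finite higher-form symmetries is unbroken. For the 1-form symmetry of a gauge theory, this decides whether the anomaly permits a gapped confining phase. The anomaly must be trivial on mapping tori of certain connected sums of sphere bundles carrying the unbroken fluxes, and there is one further, purely gravitational, condition when $d\equiv3\bmod4$. When these conditions hold, we construct the theory as a finite higher gauge theory. The result covers bosons, fermions and higher groups, and it covers time reversal outside the dimensions $125,253,509,\dots$. It answers a question of Córdova and Ohmori. We show that their obstructions miss some cubic anomalies, and that a product of finite symmetries can be preserved as soon as every three of its factors can.

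## 1. Introduction

A quantum system with a 't Hooft anomaly cannot have a trivial gapped vacuum. It may break the symmetry, stay gapless, or develop topological order. Some anomalies exclude the last option unless the symmetry is also broken, a phenomenon known as *symmetry-enforced gaplessness* [WS14]. The case of higher-form symmetries is of particular interest, because a gauge theory confines when its 1-form symmetry is unbroken.

Córdova–Ohmori [CO19a] found general obstructions to a symmetry-preserving topological field theory (TFT). They evaluate the anomaly on mapping tori of a product of two spheres, with flux through the spheres for symmetries of form degree at most one. They asked whether these are the only obstructions, and soon found another using the K3 surface [CO19b]. Recent no-go results treat Bockstein anomalies [HC26] and sphere bundles over surfaces [AT26]. In their paper on fermionic anomaly indicators, Debray–Ye–Yu [DYY23, §7] discuss this as "Clay's problem" and ask for a necessary and sufficient condition.

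The main source of examples is *symmetry extension*: one enlarges the symmetry until the anomaly disappears and then gauges the kernel [TvK15, WWW18, Tac20, KOT19]. Debray–Ye–Yu [DYY25] used it to settle the problem for finite 0-form fermionic symmetries in $d=4$. Higher-form symmetries present an additional difficulty. Even if the resulting gauge theory has a unique vacuum, its extended operators may be charged, so that the symmetry is broken after all.

In this paper we solve the problem for any prescribed set of finite higher-form symmetries. We first build an infinite symmetry extension from a wedge of spheres and use surgery to identify the obstruction to making it preserve the symmetry. We then show that this extension can be made finite without creating new obstructions.

### 1.1. Summary of Main Results

1. In §2 we define a *handlebody* to be a boundary connected sum of two kinds of blocks. These are disc bundles over the circle with any holonomy, and products $S^k\times D^{d+1-k}$ whose flux through $S^k$ is zero or lies in a given set $\mathcal U$. A *Heegaard manifold* is a union of two handlebodies along their boundary. A *Milnor manifold* is a sum of $E_8$ plumbings closed up by a disc; these exist only if $d\equiv3\bmod4$.

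   **Main Theorem.** *Let $d\ge4$. If the symmetry contains time reversal, assume that $d$ is not of the form $2^j-3$ with $j\ge7$. Let $\alpha$ be an anomaly of finite order, and let $\mathcal U$ be a finite set of finite-order symmetries of form degrees between $1$ and $d-2$. The following are equivalent.*

   (a) *$\alpha$ has a simple unitary boundary theory preserving $\mathcal U$.*

   (b) *$\alpha=1$ on all Heegaard manifolds and all Milnor manifolds.*

   (c) *$\alpha=1$ on all mapping tori of boundaries of handlebodies and all Milnor manifolds.*

   (d) *$\alpha$ has a boundary theory as in (a) which is a finite higher gauge theory.*

   Here *simple* means that the vacuum on $S^{d-1}$ is unique, so that the 0-form symmetry is unbroken. Necessity is proved in §3 and sufficiency in §4 and §6.

2. As a warmup, in §5 we reduce the criterion to three explicit conditions for a $(3+1)$-d spin theory with a product of 0-form and 1-form symmetries.

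3. In §7 we exhibit a cubic anomaly which forbids a symmetry-preserving TFT but passes the tests of [CO19a]. We then prove that a product of finite higher groups admits a symmetry-preserving TFT if and only if every product of at most three of its factors does.

4. Appendix A contains two lemmas on plumbings and homotopy spheres.

## 2. Preliminaries: Symmetry, Anomaly and Boundary Theories

### 2.1. Symmetry and Anomaly

**Definition 2.1.** A *symmetry type* is a fibration $\xi\colon B\to BO$ together with a lift of $B\mathrm{Spin}\to BO$ to $B$. We require that $B$ is connected, that $G=\pi_1B$ is finite, and that the higher homotopy groups are finitely generated. Let $w\colon G\to\{\pm1\}$ be induced by $\xi$, and for $k\ge2$ put
$$A_k=\ker(\pi_kB\to\pi_kBO).$$

Elements of $G$ are 0-form symmetries, which reverse time if $w=-1$. Elements of $A_k$ are $(k-1)$-form symmetries. The definition includes twisted orientations and the twisted spin structures of [DYY23, §2.1], for compact Lie groups and for finite higher groups. The lift makes every spin manifold a $\xi$-manifold. It also identifies $A_k$ with $\pi_k$ of the fiber of $\xi$, so a $\xi$-structure can be twisted by a flux $x\in A_k$.

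An *anomaly of finite order* is a homomorphism $\alpha\colon\Omega^\xi_{d+1}\to\mu$, where $\mu\cong\mathbb Q/\mathbb Z$ is the group of roots of unity; see [FH21]. All characters below take values in $\mu$ unless stated otherwise. Since $\mu$ is divisible, characters extend from subgroups.

Maps $T\to B$ are tacitly replaced by fibrations, and the fiber is denoted $\Phi_T$. A *$T$-manifold* is a $\xi$-manifold with a lift of its structure map to $T$. Let $\Omega(B,T)$ be the bordism group of compact $(d+1)$-dimensional $\xi$-manifolds $W$ with a lift $s$ of $\partial W$ to $T$. There is an exact sequence
$$\Omega^T_{d+1}\to\Omega^\xi_{d+1}\to\Omega(B,T)\to\Omega^T_d.\tag{2.1}$$
Gluing two pairs $(W,s)$ along a part of their boundaries where the lifts agree adds their classes.

### 2.2. Boundary Theories

We describe the bulk and its boundary together. Let $\mathrm{Bord}^{\xi,\partial}_{d+1}$ have as objects the compact $d$-dimensional $\xi$-manifolds, possibly with boundary. A morphism is a $\xi$-manifold with corners whose boundary has an incoming, an outgoing and a *free* part. Reversing a bordism and its $\xi$-structure defines $W\mapsto W^\dagger$.

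**Definition 2.2.** A *unitary boundary theory* for $\alpha$ is a symmetric monoidal functor $Z$ from $\mathrm{Bord}^{\xi,\partial}_{d+1}$ to finite-dimensional super Hilbert spaces such that:

- $Z(W^\dagger)=Z(W)^*$;
- $Z$ assigns a line to each closed $d$-manifold and the number $\alpha(N)$ to each closed $(d+1)$-manifold $N$.

It is *simple* if $\dim Z(D^d)=1$.

Thus $Z(P)$ is the state space of the boundary theory on $\partial P$. If the whole boundary of $W$ is free, the number $Z(W)$ is the partition function on $\partial W$, with $W$ used to fix its phase.

Let $x\in A_k$ with $2\le k\le d-1$, and let $P=S^{k-1}\times D^{d+1-k}$ with its bounding spin structure. Choose a small disc $D^k\subset S^{k-1}\times I$ and twist the cylinder $P\times I$ by $x$ on $D^k\times D^{d+1-k}$. This defines a unitary operator $U_x$ on $Z(P)$. It is the symmetry operator on $S^{d-k}$, and it measures the charges of the $(k-1)$-dimensional operators linking that sphere.

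**Definition 2.3.** $Z$ *preserves* $x$ if $U_x$ is the identity.

### 2.3. Test Manifolds

Fix a finite set $\mathcal U$ of finite-order elements of $A_2,\dots,A_{d-1}$. For $x\in A_k$, let $V_x$ be $S^k\times D^{d-k}$ with its spin structure twisted by $x$. For $g\in G$, let $V_g$ be a $D^{d-1}$-bundle over $S^1$ with a $\xi$-structure whose core represents $g$. Put $W_x=V_x\times I$ and $W_g=V_g\times I$.

**Definition 2.4.** The *blocks* are the $W_g$ for $g\in G$ and the $W_x$ for $x\in\mathcal U$ or $x=0$.

- A *handlebody* is a boundary connected sum of $D^{d+1}$ and finitely many blocks.
- A *Heegaard manifold* is a closed $\xi$-manifold $W\cup_\varphi-W'$, where $W,W'$ are handlebodies and $\varphi$ is an isomorphism of $\xi$-manifolds between their boundaries.
- If $d\equiv3\bmod4$, a *Milnor manifold* is a closed spin $(d+1)$-manifold obtained by attaching a disc to a boundary connected sum of $\pm E_8$ plumbings.

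Isomorphisms of $\xi$-manifolds include gauge transformations, that is, homotopies of $\xi$-structures. The same is true of the monodromy of a mapping torus.

## 3. The Obstructions

Let $Z$ be a simple unitary boundary theory for $\alpha$. The first lemma adapts arguments of [CO19a, CO19b].

**Lemma 3.1.** *Let $W,W'$ be compact connected $\xi$-manifolds with nonempty free boundary and no incoming or outgoing boundary.*

1. *If $\partial W=\partial W'$, then $Z(W)=\alpha(W\cup-W')\,Z(W')$.*
2. *$Z(D^{d+1})>0$, and $Z(W\natural W')\,Z(D^{d+1})=Z(W)Z(W')$.*
3. *$Z(W_g)>0$ for $g\in G$, and $Z(W_0)>0$ for $0\in A_k$.*

*Proof.* (1) Regarded as bordisms with outgoing boundary, $W$ and $W'$ give vectors in the line $Z(\partial W)$. These are unit vectors because doubles bound, and their ratio is $\alpha(W\cup-W')$. Now compose with the collar having one incoming and one free end.

(2) The half-ball gives the unit $e$ of the algebra $Z(D^d)$. Hence $e\neq0$ and $Z(D^{d+1})=|e|^2>0$. Removing a half-ball from $W$ leaves a multiple $\lambda e$, and removing one from $W'$ leaves a multiple $\lambda'e^*$. So $Z(W)=\lambda|e|^2$, $Z(W')=\lambda'|e|^2$ and $Z(W\natural W')=\lambda\lambda'|e|^2$.

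(3) We have $Z(V\times I)=|u|^2$, where $u\in Z(V)$ is given by half of the cylinder. The number $Z(W_g)$ is, up to sign, the trace of an invertible operator on the line $Z(D^d)$, so it is nonzero. Since $V_0$ embeds in $S^d$, the nonzero number $Z(D^{d+1})$ factors through $u\in Z(V_0)$, so $u\ne0$. ∎

**Proposition 3.2.** *For $x\in A_k$ with $2\le k\le d-1$, the following are equivalent:* (i) *$Z$ preserves $x$;* (ii) *$Z(W_x)\ne0$;* (iii) *$Z(W_x)=Z(W_0)$.*

*Proof.* Let $v\in Z(P)$ be given by $D^k\times D^{d+1-k}$. Then $Z(W_x)=\langle v,U_xv\rangle$ and $Z(W_0)=|v|^2>0$. So (i) implies (ii).

Sliding one handle over the other gives $W_x\natural W_x\cong W_0\natural W_x$. By Lemma 3.1, $Z(W_x)^2=Z(W_0)Z(W_x)$, so (ii) implies (iii).

If (iii) holds, then $U_xv=v$ by the Cauchy–Schwarz inequality. Cutting the twisted region out of $P\times I$ leaves an operator $m\colon Z(P)\otimes Z(P)\to Z(P)$ with $U_x=m(U_xv\otimes-)$ and $\mathrm{id}=m(v\otimes-)$. So (i) holds. ∎

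*Proof of* (a) ⇒ (b) ⇒ (c). If $Z$ preserves $\mathcal U$, then Lemma 3.1 and Proposition 3.2 give $Z(W)>0$ for every handlebody. The phase $\alpha(W\cup-W')=Z(W)/Z(W')$ is therefore $1$. Milnor manifolds are treated in Lemma A.1.

Cut the mapping torus of $\varphi\colon\partial W\to\partial W$ along a fiber and cap the two ends with $W$ and $-W$. This is a bordism to the Heegaard manifold $W\cup_\varphi-W$, so (b) implies (c). ∎

## 4. Finite Gauge Theories

Call $X\to B$ *truncated* if $\Phi_X$ is connected and $\pi_j\Phi_X=0$ for $j\ge d-1$. Suppose that $X$ is truncated and that $x\colon S^k\to B$ has a chosen lift $\tilde x$. Let $\Lambda$ be the space of all lifts of $x$. The lifts of $\partial W_x=S^k\times S^{d-k}$ form the space $\mathrm{Map}(S^{d-k},\Lambda)$. For each $\lambda\in\Lambda$, gluing along $S^k\times D^{d-k}$ shows that
$$\pi_{d-k}(\Lambda,\lambda)\to\Omega(B,X),\qquad y\mapsto[W_x,y]\tag{4.1}$$
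is a homomorphism. Evaluation $\Lambda\to\Phi_X$ has fiber $\Omega^k\Phi_X$ at $\tilde x$, so truncatedness gives $\pi_{d-k}(\Lambda,\tilde x)\cong\pi_{d-k}\Phi_X$. For $\lambda=\tilde x$ we write (4.1) as
$$\gamma_x\colon\pi_{d-k}\Phi_X\to\Omega(B,X).$$

**Proposition 4.1.** *Let $X\to B$ be truncated, with $\pi_*\Phi_X$ finite and with a chosen lift of each $x\in\mathcal U$. Let $\beta$ be a character of $\Omega(B,X)$ which pulls back to $\alpha$ and is trivial on the image of each $\gamma_x$. Then there is a finite higher gauge theory which is a simple unitary boundary theory for $\alpha$ and preserves $\mathcal U$.*

*Proof.* The construction is the symmetry extension of [KOT19]. Equip the objects and morphisms of $\mathrm{Bord}^{\xi,\partial}_{d+1}$ with lifts of their free boundaries to $X$, and take morphisms up to bordism. The result is a Picard groupoid with $\pi_1=\Omega(B,X)$, in which $W^\dagger$ is inverse to $W$. Every character of $\pi_1$ of a Picard groupoid comes from a symmetric monoidal functor to Hermitian super lines [FH21, Yon19]. So $\beta$ defines a unitary invertible theory of manifolds with such lifts.

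Sum over the lifts by the finite path integral [FQ93, FHLT10]. The state space $Z(P)$ consists of the flat sections of a Hermitian line bundle on the space of lifts of $\partial P$, with the $L^2$ inner product. The kernels defined by $W$ and $W^\dagger$ are adjoint, so $Z$ is a unitary boundary theory for $\alpha$. Its partition function is
$$Z(W)=\sum_{s\in\pi_0\mathrm{Lift}(\partial W)}\beta[W,s]\,\prod_{j\ge1}\bigl|\pi_j(\mathrm{Lift}(\partial W),s)\bigr|^{(-1)^j}.$$

Since $X$ is truncated, $\mathrm{Lift}(S^{d-1})\simeq\mathrm{Lift}(D^d)\simeq\Phi_X$ is connected. The line bundle on it has trivial holonomy, because a manifold that lifts entirely to $X$ is zero in $\Omega(B,X)$. Hence $Z$ is simple.

Finally, compute $Z(W_x)$ using the fibration $\mathrm{Map}(S^{d-k},\Lambda)\to\Lambda$. It is a combination, with positive coefficients, of the sums
$$\sum_{y\in\pi_{d-k}(\Lambda,\lambda)}\beta[W_x,y],\qquad\lambda\in\pi_0\Lambda.$$
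Each is the sum of a character over a finite group, so it is nonnegative. The one at $\tilde x$ is positive by hypothesis. Proposition 3.2 now shows that $x$ is preserved. ∎

The following lemma lets us pass from infinite extensions to finite ones.

**Lemma 4.2.** *Let $T\to\{T_i\}$ be a map to a cofiltered system over $B$, with all spaces of finite type. Suppose that $\operatorname{colim}H^q(T_i;A)\to H^q(T;A)$ is an isomorphism for $q\le d+1$ and all finite $G$-modules $A$. Then every character of $\Omega(B,T)$ is pulled back from some $\Omega(B,T_i)$.*

*Proof.* By the exact sequence of the triple, it suffices to make the character trivial on the relative group $\Omega_{d+1}(T_i,T)$. The character group of the latter is computed by the Atiyah–Hirzebruch spectral sequence with
$$E_2^{p,q}=H^p\bigl(T_i,T;\operatorname{Hom}(\pi_q^s,\mu)\otimes\mathbb Z^w\bigr).$$
The coefficients are unions of finite modules and the spaces have finite type. So the colimit over $i$ vanishes in total degree $d+1$. ∎

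We will use two standard facts about a finitely generated free group $F$ mapping onto $G$ [Ser97, Ch. I, §§2.6, 3]. As $Q$ runs over the finite quotients of $F$ lying over $G$,
$$\operatorname{colim}H^q(Q;A)\cong H^q(F;A),\qquad\operatorname{colim}H^q(Q;A')=0\quad(q\ge3),\tag{4.2}$$
for every finite $G$-module $A$ and every finitely generated $G$-module $A'$.

## 5. Warmup: Confinement in (3+1)-d

**Proposition 5.1.** *Let $d=4$ and $B=B\mathrm{Spin}\times BG\times K(A,2)$, with $G$ and $A$ finite. There is a simple unitary boundary theory preserving $A$ if and only if:*

1. *$\alpha$ is trivial on $\Omega_5^{\mathrm{Spin}}(K(A,2))$;*
2. *$\alpha(S^1_g\times K3)=1$ for all $g\in G$;*
3. *$\alpha(S^1_g\times S^2_x\times S^2_y)=1$ for all $g\in G$ and $x,y\in A$.*

*The theory can then be taken to be an ordinary finite gauge theory.*

*Proof.* Represent the classes in (1) by simply connected manifolds. Each manifold listed then has a handle decomposition in which the 2-handles, and dually the 3-handles, are attached along null-homotopic circles. In a spin 5-manifold these produce summands $S^2\times D^3$. So all of them are Heegaard manifolds, and §3 gives necessity.

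Conversely, let $\Gamma=BF$ be a wedge of circles generating $G$, and put $T=B\mathrm{Spin}\times\Gamma\times K(A,2)$. The group $\Omega_5^T$ is generated by the classes in (1) and by products of a circle with a simply connected spin 4-manifold. After connected sum with copies of $\pm K3$ and $S^2\times S^2$, the latter is a sum of copies of $S^2\times S^2$ [Wal64]. So $\alpha$ is trivial on $\Omega_5^T$ and extends to $\Omega(B,T)$.

By (4.2) and Lemma 4.2, it extends to $\Omega(B,X)$ for some $X=B\mathrm{Spin}\times BQ\times K(A,2)$. Here $\Phi_X$ is the classifying space of a finite group, so each $\gamma_x$ has trivial domain. Apply Proposition 4.1. ∎

In general the gauge theory has higher-form gauge fields, and the $\gamma_x$ need not vanish.

## 6. The Obstructions Are Complete

We now prove (c) ⇒ (d), keeping the hypotheses of the Main Theorem.

### 6.1. Lifts of a Connected Sum

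Write $\mathcal U=\{x_a\}$ with $x_a\in A_{k_a}$, and choose generators $g_1,\dots,g_r$ of $G$. Let $V$ be $D^d$ with one trivial handle for each $V_{g_i}$ and each $V_{x_a}$. It has the spine
$$Y=\Gamma\vee S,\qquad\Gamma=\bigvee_iS^1,\qquad S=\bigvee_aS^{k_a},$$
which maps to $B$. Let $t_1,\dots,t_r$ be the basis of the free group $F=\pi_1Y$. Put $W=V\times I$ and $M=\partial W=V_+\cup V_-$, where $V_\pm$ are the two halves of the double.

Given $Y\to T\to B$, the retraction $W\to Y$ defines the *standard lift* of $W$ to $T$. Let $E(T)$ be the set of homotopy classes of lifts of $M$ which are standard on $V_+$.

The complement $M^\circ$ of an open disc in $V_-$ inside $M$ is homotopy equivalent to the wedge of $Y$ with the belt spheres $S^{d-k_a}$ and $S^{d-1}$ of $W$. The belt spheres bound discs in $W$. Hence a lift of $M^\circ$, standard on $V_+$, is described by an element
$$(y,z)\in\Pi(T):=\prod_a\pi_{d-k_a}\Phi_T\times(\pi_{d-1}\Phi_T)^r.$$
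From now on all actions of fundamental groups on homotopy groups are multiplied by the sign $w$. The obstruction to extending the lift over the top cell is
$$o(y,z)=\sum_ao_a(y_a)+\sum_i(t_i-1)z_i\in\pi_{d-1}\Phi_T.\tag{6.1}$$
Here $o_a$ is natural in $T$. Writing a bar for images in $\pi_*T$, we have
$$\overline{o_a(y_a)}=\begin{cases}\pm[x_a,\bar y_a]&k_a\le d-2,\\ \pm(\bar y_a-1)x_a&k_a=d-1.\end{cases}\tag{6.2}$$

Indeed, the attaching map of the top cell of a connected sum is the sum of those of its summands, which are the Whitehead products and differences displayed. Each lies in $\pi_d(W,M^\circ)=\ker(\pi_{d-1}M^\circ\to\pi_{d-1}W)$, and $o$ is the image of their sum in $\pi_d(B,T)=\pi_{d-1}\Phi_T$. Two extensions over the top cell differ by an element of $\pi_d\Phi_T$.

If $T$ is truncated, it follows that $s\in E(T)$ is determined by $y$, which is arbitrary. Such an $s$ is a connected sum of lifts of the boundaries of the blocks, so
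$$[W,s]=\sum_a\gamma_{x_a}(y_a).\tag{6.3}$$
These classes form a subgroup, which we denote $\operatorname{im}\gamma$.

For general $T$, let $T\to X_T\to B$ be the Moore–Postnikov factorization in which $X_T$ is truncated and $T\to X_T$ has $(d-2)$-connected fiber.

**Lemma 6.1.** *Suppose that $\pi_1T$ is a finitely presented quotient of $F$. If $\omega\in\Omega^\xi_{d+1}$ maps into $\operatorname{im}\gamma\subset\Omega(B,X_T)$, then $\omega=[W\cup-C]$ for a $T$-manifold $C$ with boundary $(M,s)$, where $s\in E(T)$.*

*Proof.* By (6.3) and (2.1), this holds with $X_T$ in place of $T$. After surgery in its interior, $C$ is connected and $\pi_1C\cong\pi_1X_T=\pi_1T$. The loops $t_i$ can be pushed into $\partial V$, so $(C,V_-)$ is 1-connected. For any local coefficients, duality gives
$$H^j(C,V_+)\cong H_{d+1-j}(C,V_-)=0\qquad(j\ge d).$$
These groups contain all the obstructions to lifting $C$ from $X_T$ to $T$ relative to $V_+$. ∎

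### 6.2. Surgery

**Proposition 6.2.** *Let $C$ be a $Y$-manifold with boundary $(M,s)$, where $s\in E(Y)$. Then $W\cup-C$ is bordant to a mapping torus of the boundary of a handlebody, plus possibly a Milnor manifold.*

*Proof.* First, $s\colon V_-\to Y$ is a homotopy equivalence. Each core of $V_-$ can be pushed into $\partial V$, where $s$ is standard. For cores of dimension at most $d-2$ this can be done through based maps. So $s$ is the identity on $F$ and sends each sphere of $S$ to an $F$-translate of itself, which proves the claim. Regard $C$ as a cobordism from $V_+$ to $V_-$ relative to $\partial V$.

*Case $d=2m$.* We follow the proof of Kreck's stable diffeomorphism theorem [Kre99], whose relevance to TFTs is developed in [RSP22]. By surgery below the middle dimension, assume that $C\to Y$ is $m$-connected. Both pairs $(C,V_\pm)$ are then $(m-1)$-connected, with equal fundamental groups. Handle trading [Wal71], which is also valid when $\dim C=5$, leaves only handles of index $m$ and $m+1$ relative to $V_+$.

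The retraction $C\to Y\simeq V_+$ turns the core of each $m$-handle into a null-homotopy of its attaching sphere. Since $2(m-1)+1<2m$, general position turns these null-homotopies into an isotopy to a trivial link. The $m$-handles therefore contribute $D^{m+1}$-bundles over $S^m$ whose cores are null-homotopic in $Y$. These bundles are stably trivial, hence trivial, so they are blocks $W_0$.

The same argument applies from $V_-$, and the numbers of handles agree by an Euler characteristic count. Cutting at the middle level gives
$$W\cup-C=W'\cup_\varphi-W',\qquad W'=W\natural W_0\natural\cdots\natural W_0.$$
This is bordant to the mapping torus of $\varphi$.

*Case $d$ odd.* The $Y$-structure defines a degree one normal map $C\to V\times I$ which is the identity on $V_+$ and a homotopy equivalence on the boundary. Its surgery obstruction lies in $L_{d+1}(\mathbb Z[F],w)$ [Wal70]. Since $d+1$ is even, this group is a quotient of $L_{d+1}(\mathbb Z)$, and it has order at most two if $w\ne1$ [Cap73]. The group $L_{d+1}(\mathbb Z)$ is generated by the framed $E_8$ or Kervaire plumbing $P$. The boundary $\Sigma=\partial P$ generates the subgroup $bP_{d+1}$ of the group $\Theta_d$ of homotopy spheres.

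Choose $j$ so that $C\natural jP$, formed along $V_-$, has zero obstruction. We take $j\in\{0,1\}$ if $w\ne1$ or $d\equiv1\bmod4$. Then $C\natural jP$ is $Y$-bordant relative to its boundary to an $h$-cobordism. This is a product, since $d\ge5$ and $\mathrm{Wh}(F)=0$ [Sta65]. In particular $V\#j\Sigma\cong V$ relative to the boundary.

We claim that $j\Sigma=0$. If $w=1$, this is Lemma A.2. If $w\ne1$, that lemma gives $j\Sigma\in2\Theta_d$. For $d=5,13,29,61$ we have $bP_{d+1}=0$; see [Bro69, BJM84]. In the other dimensions allowed by our hypothesis, $bP_{d+1}$ is a cyclic direct summand of $\Theta_d$ of even order [Bru]. Its generator is not divisible by two, so $j=0$.

We can thus close up $jP$ by a disc to get a spin manifold $\hat P$, and $C\natural jP\cong C\#\hat P$ as $\xi$-manifolds. Hence
$$[W\cup-C]=[W\cup_\varphi-W]+[\hat P]$$
for some $\varphi$, where the last term is absent if $j=0$.

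If $d\equiv3\bmod4$, then $\hat P$ is a Milnor manifold. If $d\equiv1\bmod4$ and $j=1$, the Kervaire sphere is standard, which forces $d\equiv5\bmod8$ [Bro69]. Then $\pi_dO=0$, so $\hat P$ is stably parallelizable. A stably parallelizable manifold of dimension $6\bmod8$ is a spin boundary [ABP67]. ∎

### 6.3. Finite Approximations

A finite approximation to $Y$ admits new lifts of $M$, and these could give new obstructions. We show that they do not.

For a finite quotient $Q$ of $F$ over $G$, let $K_Q$ be the $(d+3)$-skeleton of the bar construction $BQ$. The obstructions to lifting $K_Q\to BG$ to $B$ lie in $H^{j+1}(Q;\pi_jB)$ for $j\ge2$. By (4.2) they can be killed in turn by enlarging $Q$. Fix one such lift, and consider only larger quotients from now on. After a homotopy of $\Gamma\to B$ we have compatible maps
$$Y\to Y_Q:=K_Q\vee S\to B.$$
By (4.2), the system $\{Y_Q\}$ satisfies the hypothesis of Lemma 4.2.

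The next lemma is a fiberwise form of profinite completion [AM69].

**Lemma 6.3.** *Let $T\to B$ have connected fiber, with $\pi_1T$ finite and all $\pi_jT$ finitely generated. Let $\beta$ be a character of $\Omega(B,T)$. Then there is a factorization $T\to X\to B$ such that $\pi_*\Phi_X$ is finite, $\pi_*\Phi_T\to\pi_*\Phi_X$ is onto, and $\beta$ is pulled back from $\Omega(B,X)$.*

*Proof.* Put $Q=\pi_1T$ and $T_0=B\times_{BG}BQ$. Let $T_k$ be the Moore–Postnikov stages of $T\to T_0$. The fibration $T_k\to T_{k-1}$ has fiber $K(\pi,k)$ for a finitely generated $Q$-module $\pi$, and it is classified by a twisted cocycle $\kappa$.

We construct, by induction on $k$, a tower $\{X_n\}$ under $T_k$ and over $T_0$ with two properties:

- The homotopy groups of the fiber of $X_n\to T_0$ are finite quotients of those of the fiber of $T_k\to T_0$.
- $\operatorname{colim}H^*(X_n;A)\cong H^*(T_k;A)$ for all finite $Q$-modules $A$.

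For $k=0$ take the constant tower. Suppose the tower for $T_{k-1}$ is given. The second property says that the spaces of twisted cocycles on the $X_n$ with finite coefficients have colimit weakly equivalent to that on $T_{k-1}$. So cocycles, and homotopies between them, descend to the tower. After passing to a subsequence, the reductions $\kappa\bmod n!$ descend compatibly to the $X_n$.

The resulting $K(\pi/n!\pi,k)$-fibrations form the tower for $T_k$. The first property is clear. The second follows by comparing Serre spectral sequences, since
$$\operatorname{colim}_nH^*(K(\pi/n!\pi,k);A)\cong H^*(K(\pi,k);A).$$
Now take $k=d+2$ and apply Lemma 4.2. ∎

For a set $J$, let $S_J$ be the wedge of $J$ copies of $S$. Passing to universal covers gives, equivariantly,
$$\pi_jY=\pi_jS_F,\qquad\pi_jY_Q=\pi_jS_Q\qquad(2\le j\le d+2).$$
A set-theoretic section of $F\to Q$ shows that $\pi_jY\to\pi_jY_Q$ is onto in this range. Define functors of the pointed set $J_+$ by
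$$\mathcal L(J)=\pi_{d-1}S_J,\qquad\mathcal D(J)=\bigoplus_{k_a\le d-2}\mathbb Z[J]\otimes\pi_{d-k_a}S_J.$$
Let $b\colon\mathcal D\to\mathcal L$ send $\tau\otimes y$ to $\pm[x_{a,\tau},y]$, where $x_{a,\tau}$ is the sphere $S^{k_a}$ in the copy indexed by $\tau$ and the signs are those of (6.2). For $J=F$ or $Q$, the map $y\mapsto1\otimes y$ identifies $\bigoplus_{k_a\le d-2}\pi_{d-k_a}S_J$ with the coinvariants $\mathcal D(J)_J$.

**Lemma 6.4.** *For every $Q$ there is a larger finite quotient $Q'$ of $F$ such that*
$$H_1(Q';\mathcal L'(Q'))\to H_1(Q;\mathcal L'(Q))$$
*is zero for every quotient functor $\mathcal L'$ of $\mathcal L$.*

*Proof.* Let $K=\ker(F\to Q)$ and $Q'=F/[K,K]K^n$, where $n=d!\,|Q|$. Suppose $h\in F$ has order $m\le d$ in $Q'$. The group $H=\langle h\rangle K$ is free and $mh\in nH^{\mathrm{ab}}$, so $h\in|Q|\,H^{\mathrm{ab}}$. Thus $h$ is trivial in the cyclic group $H/K$. Hence every element of order at most $d$ in $Q'$ dies in $Q$.

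Collapsing the copy of $S$ indexed by $\tau\in Q'$ defines an idempotent $e_\tau$ on $\mathcal L'(Q')$. These commute, so $\mathcal L'(Q')$ is the sum of the images $\mathcal L'_J$ of
$$\prod_{\tau\in J}(1-e_\tau)\prod_{\tau\notin J}e_\tau,\qquad J\subset Q'.$$
By Hilton's theorem [Hil55], $\mathcal L'_J=0$ unless $1\le|J|\le d$, since a Whitehead product involving more than $d$ spheres has degree above $d-1$.

The group $Q'$ permutes the summands. The stabilizer of such a $J$ acts freely on $J$, so it has order at most $d$ and dies in $Q$. By Shapiro's lemma, the map in question factors on each summand through $H_1$ of the trivial group. ∎

**Proposition 6.5.** *Let $Y_{Q_0}\to X_0\to B$ be a factorization such that $\pi_*\Phi_{X_0}$ is a finite quotient of $\pi_*\Phi_{Y_{Q_0}}$. Then for some larger $Q$, the sets $E(Y_Q)$ and $E(Y)$ have the same image in $E(X_0)$.*

*Proof.* Let $n_0$ annihilate $\pi_{d-1}\Phi_{X_0}$. The group $\mathcal L(Q_0)$ is finitely generated, and is rationally spanned by translates of the spheres of $S$ and their iterated Whitehead products. Since the $x_a$ have finite order, its image in $\pi_{d-1}B$ is finite. Let $n_1$ annihilate that image.

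Put $K=\ker(F\to Q_0)$ and $Q_1=F/[K,K]K^{n_0n_1}$. Apply Lemma 6.4 twice to obtain $Q\to Q_2\to Q_1$. Let $s\in E(Y_Q)$ have coordinates $(y,z)$. We use the same letters for their images at the smaller quotients. The tuple $(\bar y,\bar z)$ solves the equation
$$\sum_{k_a\le d-2}\pm[x_a,\bar y_a]+\sum_{k_a=d-1}\pm(\bar y_a-1)x_a+\sum_i(t_i-1)\bar z_i=0.\tag{6.4}$$

*Step 1: lifting $\bar y$.* If $k_a=d-1$, then $\bar y_a$ is trivial in $G$, so $w(\bar y_a)=1$. Thus (6.4) shows that $u=\sum_{k_a\le d-2}1\otimes\bar y_a$ has $b(u)=0$ in the coinvariants $\mathcal L(Q)_Q$. The exact sequence
$$H_1(Q;\operatorname{coker}b)\to(\operatorname{im}b)_Q\to\mathcal L(Q)_Q$$
and Lemma 6.4 show that $b(u)=0$ in $(\operatorname{im}b)_{Q_2}$.

The class of $u$ in $\mathcal D(Q_2)_{Q_2}$ is therefore represented by an element of $\ker b$. A section of $F\to Q_2$ lifts this element to $\ker b\subset\mathcal D(F)$. So for $k_a\le d-2$, the classes $\bar y_a\in\pi_*Y_{Q_2}$ have lifts $y'_a\in\pi_*Y$ with $\sum\pm[x_a,y'_a]=0$ in $\mathcal L(F)_F$. Lift the remaining $\bar y_a$ to $F$ arbitrarily. We can then choose $z'$ so that $(y',z')$ solves (6.4) in $\pi_{d-1}Y$.

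*Step 2: correcting $z$.* Over $Q_2$, the difference $\delta=\bar z-z'$ satisfies $\sum(t_i-1)\delta_i=0$. Let $R(Q)$ be the kernel of the map $\mathbb Z[Q]^r\to\mathbb Z[Q]$ given by $\rho\mapsto\sum(t_i-1)\rho_i$. For any $Q$-module $L$,
$$H_1(Q;L)=\Bigl\{\delta\in L^r:\sum(t_i-1)\delta_i=0\Bigr\}\Big/R(Q)L.$$
By Lemma 6.4, over $Q_1$ we have $\delta\in R(Q_1)\mathcal L(Q_1)$.

Now $R(Q)$ is the first homology of the $Q$-cover of $\Gamma$, namely $\ker(F\to Q)^{\mathrm{ab}}$. So $R(Q_1)$ maps into $n_0n_1R(Q_0)$, and over $Q_0$ we have
$$\delta=n_0n_1\sum_j\rho_j\ell_j,\qquad\rho_j\in R(Q_0),\quad\ell_j\in\mathcal L(Q_0).$$
Lift $n_1\ell_j$ to $\tilde\ell_j\in\pi_{d-1}\Phi_{Y_{Q_0}}$, and put
$$c=\Bigl(y,\ z-n_0\sum_j\rho_j\tilde\ell_j\Bigr)\in\Pi(Y_{Q_0}).$$
Then $o(c)=0$ by (6.1). Moreover, $c$ agrees with $(y,z)$ in $\Pi(X_0)$, and with $(y',z')$ in $\pi_*Y_{Q_0}$.

*Step 3: lifting to $Y$.* The space $\Phi_Y$ is the homotopy pullback of $Y$ and $\Phi_{Y_{Q_0}}$ over $Y_{Q_0}$. Since $Y\to Y_{Q_0}$ is onto on homotopy groups through degree $d+1$,
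$$\pi_j\Phi_Y=\pi_jY\times_{\pi_jY_{Q_0}}\pi_j\Phi_{Y_{Q_0}}\qquad(1\le j\le d).$$
Thus $(y',z')$ and $c$ define an element $c'\in\Pi(Y)$. Both components of $o(c')$ vanish, so $c'$ extends to some $s'\in E(Y)$.

In $E(X_0)$, the lifts $s$ and $s'$ differ only by an element of $\pi_d\Phi_{X_0}$. That element lifts to $\pi_d\Phi_Y$, so we can correct $s'$ on the top cell to make them agree. The reverse inclusion of images is clear. ∎

### 6.4. Proof of the Main Theorem

Assume (c). By Lemma 6.1 and Proposition 6.2, $\alpha$ is trivial on the preimage of $\operatorname{im}\gamma\subset\Omega(B,X_Y)$. So $\alpha$ extends to a character of $\Omega(B,X_Y)/\operatorname{im}\gamma$. Let $\beta$ be its pullback to $\Omega(B,Y)$. By (6.3),
$$\beta[W,s]=1\qquad\text{for all }s\in E(Y).$$

By Lemmas 4.2 and 6.3, $\beta$ comes from a character $\beta_0$ of $\Omega(B,X_0)$ for some $Y_{Q_0}\to X_0$ as in Proposition 6.5. That proposition gives a quotient $Q$ with $\beta_0[W,s]=1$ for all $s\in E(Y_Q)$.

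Suppose $\omega\in\Omega^\xi_{d+1}$ maps into $\operatorname{im}\gamma\subset\Omega(B,X_{Y_Q})$. By Lemma 6.1, its image in $\Omega(B,Y_Q)$ is $[W,s]$ for some $s\in E(Y_Q)$. Hence $\alpha(\omega)=\beta_0[W,s]=1$. So $\alpha$ extends to a character of $\Omega(B,X_{Y_Q})$ which is trivial on $\operatorname{im}\gamma$.

Apply Lemma 6.3 to this character. We obtain $X$ such that $\pi_*\Phi_X$ is a finite quotient of $\pi_*\Phi_{X_{Y_Q}}$. Therefore $X$ is truncated, and the descended character is still trivial on $\operatorname{im}\gamma$. Proposition 4.1 gives (d). The implication (d) ⇒ (a) is immediate, and (a) ⇒ (b) ⇒ (c) was proved in §3. ∎

## 7. Cubic Anomalies

The following generalizes the genus three Heegaard splitting of the 3-torus.

**Proposition 7.1.** *Let $N=S^a\times S^b\times S^c$, with $a,b,c\ge1$ and $a+b+c=d+1$. Give $N$ a $\xi$-structure for which a tubular neighborhood of each factor is a block. Then $N$ is a Heegaard manifold.*

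*Proof.* Take the sum of the three height functions, each with values in $[0,1]$, and cut $N$ at level $3/2$. The lower half is a disc with three handles attached along the coordinate spheres of $\mathbb R^a\oplus\mathbb R^b\oplus\mathbb R^c$.

Choose unit vectors $e_1,e_2,e_3$ in the three summands. The attaching spheres bound disjoint hemispheres, pointing towards $e_2+e_3$, $e_1-e_3$ and $-e_1-e_2$ respectively. So the lower half is the boundary connected sum of the three blocks. The same holds for the upper half. ∎

**Example 7.2.** Let $d=6$ and $B=BSO\times K(\mathbb Z/3,2)\times K(\mathbb Z/3,3)$, with background fields $b$ and $c$. Put
$$\alpha(N)=\exp\Bigl(\frac{2\pi i}{3}\int_Nb^2c\Bigr).$$
On $S^2\times S^2\times S^3$ with unit fluxes, the integral is $2$. So no simple unitary boundary theory preserves both symmetries.

However, $\alpha$ is trivial on every mapping torus of a product of two spheres. For the fibers $S^1\times S^5$, $S^2\times S^4$ and $S^3\times S^3$, the Wang sequence gives $c=0$, $b^2=0$ and $b=0$ respectively. Also $c=0$ on every $S^5$-bundle over a surface. Thus this anomaly passes the mapping torus test of [CO19a] and the sphere bundle test of [AT26].

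Sufficiency in the Main Theorem shows that no obstruction ever needs a fourth symmetry.

**Theorem 7.3.** *Let $B=B_0\times B_1\times\dots\times B_n$, where $B_0$ is a symmetry type and $B_1,\dots,B_n$ classify finite higher groups. Let $d$ be as in the Main Theorem. For $J\subset\{1,\dots,n\}$, let $\alpha_J$ be the restriction of $\alpha$ to $B_0\times\prod_{i\in J}B_i$. Let $\mathcal U_J$ consist of all elements of $\pi_k\prod_{i\in J}B_i$ for $2\le k\le d-1$.*

*Then $\alpha$ has a simple unitary boundary theory preserving $\mathcal U_{\{1,\dots,n\}}$ if and only if each $\alpha_J$ with $|J|\le3$ has one preserving $\mathcal U_J$.*

*Proof.* One direction is restriction. For the other we verify (b). The case $J=\varnothing$ handles Milnor manifolds, so let $N$ be a Heegaard manifold.

Let $c_i$ be the idempotent on $\Omega^\xi_{d+1}$ which makes the map to $B_i$ constant. Put
$$p_J=\prod_{i\in J}(1-c_i)\prod_{i\notin J}c_i,\qquad\text{so that}\qquad[N]=\sum_Jp_J[N].$$
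For $J\neq\varnothing$, the stable splitting of a product identifies the image of $p_J$ with the reduced $B_0$-bordism of $\bigwedge_{i\in J}B_i$. Under this identification, $p_J[N]$ is the reduced class of $N\to\bigwedge_{i\in J}B_i$.

Each half of $N$ is homotopy equivalent to a wedge of spheres, so $N$ is covered by four open sets which contract in $N$. The diagonal $N\to N^{\wedge4}$ is therefore null-homotopic, and $p_J[N]=0$ for $|J|\ge4$.

Hence $[N]$ is an integer combination of the classes obtained from $N$ by keeping at most three of the backgrounds. Each is a Heegaard manifold for some $\mathcal U_J$ with $|J|\le3$, so $\alpha(N)=1$. ∎

The number three is sharp. Take three $\mathbb Z/2$ symmetries with backgrounds $x,y,z$ of total degree $d+1$ and anomaly $(-1)^{\int xyz}$. Every pair is free of anomaly, but Proposition 7.1 obstructs the triple.

## 8. Conclusion and Discussion

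For $d\ge4$, with the exception stated in the Main Theorem, we have determined which sets of finite higher-form symmetries an anomaly allows to remain unbroken in a unitary TFT. As in [CO19a], conclusions about gapped phases rest on the assumption that such phases are described by TFTs. We close with the cases and questions that remain.

1. The theorem does not cover $d=3$, where the gravitational condition must change. The K3 surface plays the role of a Milnor manifold there. Yet the time-reversal anomaly of $SO(3)_3$ computed in [DYY23] is $-1$ on it.

2. The restriction on $d$ in the presence of time reversal is used once, in Proposition 6.2, to know that an exotic Kervaire sphere is not divisible by two. The implications (a) ⇒ (b) ⇒ (c) hold without it.

3. Our gauge groups are large. It would be interesting to find the smallest theory with a given anomaly and a given set of unbroken symmetries.

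## Appendix A. Plumbings and Homotopy Spheres

The first lemma is related to the observation of Krannich–Randal-Williams [KRW20] that Milnor spheres die in finite quotients of certain mapping class groups. We give a direct proof.

**Lemma A.1.** *Let $d+1=2m$ with $m\ge4$ even. If $\alpha$ has a simple unitary boundary theory $Z$, then $\alpha=1$ on all Milnor manifolds.*

*Proof.* By [Wal62], a stably parallelizable manifold obtained from $D^{2m}$ by attaching $m$-handles is determined by its intersection form, and every even form occurs. Let $\Lambda$ be the group of even symmetric $8\times8$ integer matrices, and let $P_q$ be the manifold with form $q\in\Lambda$. Then $f(q)=Z(P_q)$ is invariant under $GL_8(\mathbb Z)$.

Let $H=\natural^8(S^{m-1}\times D^m)\subset S^d$ be standard, and let $v\in Z(H)$ be given by $D^{d+1}$. Consider the orientation-preserving diffeomorphisms $\varphi$ of $H$ which act trivially on homology and have stably null-homotopic derivative. Gluing two discs along $H$ by $\varphi$ gives $P_{q(\varphi)}$, where $q(\varphi)$ is the linking matrix of the images of the framed cores. On $H_{m-1}(\partial H)$, the map $\varphi$ fixes the meridians and adds $q(\varphi)$ times the meridians to the longitudes. So $\varphi\mapsto q(\varphi)$ is a homomorphism.

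This homomorphism is onto. Band sum the cores with a copy of the attaching link of $P_q$ placed in a small ball. Thickening gives an embedding $H\to\operatorname{int}H$ which is a homotopy equivalence. By the $h$-cobordism theorem it is isotopic to a diffeomorphism.

Choose $\varphi_1,\varphi_2,\dots$, with spin lifts, mapping to a basis $q_1,q_2,\dots$ of $\Lambda$. Then
$$f\Bigl(\sum n_iq_i\Bigr)=\bigl\langle v,\,Z(\varphi_1)^{n_1}Z(\varphi_2)^{n_2}\cdots v\bigr\rangle.$$
Diagonalizing each of these unitary operators shows that $f$ is a finite linear combination of characters $\Lambda\to U(1)$. The characters that occur are permuted by $GL_8(\mathbb Z)$, so each is fixed by a subgroup of finite index. The coinvariants of such a subgroup on $\Lambda$ are finite, by Zariski density. Thus all these characters have finite order, and $f(q)$ depends only on $q$ modulo some integer $n$.

Let $h$ be the hyperbolic form of rank $8$. The forms $\pm E_8$ are even unimodular of determinant one, so they are isomorphic to $h$ over every $\mathbb Z_p$. The isomorphisms can be given determinant one by composing with a reflection of $h$. Since $SL_8(\mathbb Z)\to SL_8(\mathbb Z/n)$ is onto, $f(\pm E_8)=f(h)$.

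Finally, $P_h$ is a punctured $\#^4(S^m\times S^m)$, and this connected sum is a spin boundary. So $f(h)=Z(D^{d+1})$, and Lemma 3.1 gives the result. ∎

**Lemma A.2.** *Let $d\ge5$, let $V$ be as in §6.1, and let $\Sigma\in\Theta_d$. Suppose $V\#\Sigma\cong V$ relative to the boundary. Then $\Sigma=0$ if $w=1$, and $\Sigma\in2\Theta_d$ otherwise.*

*Proof.* If $w=1$, embed $V$ in $S^d$ and extend the diffeomorphism by the identity.

Otherwise let $L$ be the nonorientable linear $S^{d-1}$-bundle over $S^1$, and embed $V$ in $L$ away from a section. We obtain a diffeomorphism $L\#\Sigma\cong L$ inducing the identity on $\pi_1$. The universal cover is $S^{d-1}\times\mathbb R$, and its deck transformation $t$ reverses orientation.

Let $S,S'$ be disjoint parametrized spheres separating the ends, with $S'$ to the right of $S$. Capping the region between them with two discs gives a homotopy sphere $[S,S']\in\Theta_d$. This construction is additive, and $[tS,tS']=-[S,S']$.

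Take lifts $S_1$ of a fiber of $L$ and $S_2$ of a fiber of $L\#\Sigma$, with $S_2$ far to the right. Then $[S_1,tS_1]=0$ and $[S_2,tS_2]=\pm\Sigma$. Computing $[S_1,tS_2]$ in two ways gives $[S_1,S_2]\pm\Sigma=-[S_1,S_2]$. ∎
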